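\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\VV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\li}{\operatorname{li}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Primes in progressions and prime denominators]
{On the distribution of primes in progressions and of fractions with prime denominators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q$ be a large integer and choose a reduced residue class modulo $q$ at random. For almost all $q$, and uniformly in $q\leq x\leq q(\log q)^A$, we evaluate every moment of the number of primes up to $x$ in this class. It follows that the least prime in the class is exponentially distributed in the limit, and that the error term in the prime number theorem for progressions is Gaussian when the classes contain many primes. Summing over $q$ extends the Barban--Davenport--Halberstam theorem to moments of all orders, as Hooley's Gaussian conjecture predicts. Previously the second and third moments were known. The same argument shows that fractions with prime denominators have Poissonian correlations of all orders and exponentially distributed gaps. All results are unconditional.
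\end{abstract}

\maketitle

\section{Introduction}

Linear patterns of primes can now be counted, both asymptotically \cite{Bi,GT,GTZ} and with strong error terms \cite{Le,LSS,MTW,TT}. We combine these results with a parametrization of fractions like the one that Boca and Gologan \cite{BG} used for the linear flow in a honeycomb. Our purpose is to find how the primes are shared among the residue classes of a large modulus, and how fractions with prime denominators are spaced.

Let $\PP$ be the set of primes. For $\gcd(a,q)=1$ let $p(q,a)$ be the least prime congruent to $a$ modulo $q$, and put
\begin{equation*}
\pi(x;q,a)=\sum_{\substack{p\leq x\\ p\equiv a\ (q)}}1,\qquad
E(x;q,a)=\sum_{\substack{p\leq x\\ p\equiv a\ (q)}}\log p-\frac{x}{\varphi(q)} .
\end{equation*}
We write $\E^*$ for the mean over the integers $1\leq a\leq q$ coprime to $q$. The expected size of $\pi(x;q,a)$ is
\begin{equation*}
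\lambda=\frac{\li (x)}{\varphi(q)},\qquad \li (x)=\int_2^x\frac{dy}{\log y}.
\end{equation*}
Let $m_r(\lambda)$ be the $r$th central moment of the Poisson law of mean $\lambda$, and $\mu_r$ the $r$th moment of the standard normal law. Thus $m_r(\lambda)$ is the sum of $\lambda^{\#\Pi}$ over the partitions $\Pi$ of $\{1,\dots,r\}$ without singletons, and $m_r(\lambda)=\mu_r\lambda^{r/2}+O_r(\lambda^{(r-1)/2})$ for $\lambda\geq 1$.

Our main result is that almost every modulus follows the Poisson model.

\begin{theorem}\label{T1}
{\em (i)} Fix an integer $r\geq 1$ and $A,B\geq 1$. For all but $O(N(\log N)^{-B})$ integers $q\in(N,2N]$ we have, uniformly in $q\leq x\leq q(\log q)^A$,
\begin{equation}\label{1.1}
\E^*\big(\pi(x;q,a)-\lambda\big)^r=m_r(\lambda)+O\left((1+\lambda)^{r/2}\,\frac{(\log\log q)^4}{\log q}\right).
\end{equation}

{\em (ii)} There is a set $\mathcal Q$ of positive integers, missing only $O(N(\log N)^{-2})$ integers up to $N$, along which the following limits hold for a uniformly random reduced class $a$ modulo $q$. For every $s>0$, the variable $\pi(s\varphi(q)\log q;q,a)$ converges to the Poisson law of mean $s$. In particular
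\begin{equation*}
\frac{1}{\varphi(q)}\,\#\big\{a:\ p(q,a)>s\varphi(q)\log q\big\}\longrightarrow e^{-s}.
\end{equation*}
If $x/(\varphi(q)\log q)\to\infty$ and $x\leq q(\log q)^A$ for some fixed $A$, then $E(x;q,a)/\sqrt{x\log x/\varphi(q)}$ converges to the standard normal law, together with all its moments.
\end{theorem}

The set $\mathcal Q$ contains almost all primes as well as almost all integers. Leung \cite{Leu}, following Gallagher \cite{Ga} and Montgomery and Soundararajan \cite{MS}, derived these three limit laws for every large $q$ from a uniform Hardy--Littlewood conjecture. Unconditionally, Erd\H os \cite{Er} showed that $p(q,a)\leq s\varphi(q)\log q$ for a positive proportion of the classes.

Our motivation is Hooley's conjecture that $E(x;q,a)$ is normally distributed \cite{H7,H8}, and the resulting problem of evaluating its moments on average over $q$. The second moment is given by the theorem of Montgomery \cite{Mo} and Hooley \cite{H1}, which refines that of Barban, Davenport and Halberstam. The third was obtained by Hooley \cite{H8}, and in a modified form by Vaughan \cite{Va}. As far as we know, no higher moment has been evaluated unconditionally. The case $r=3$ of the next statement is Hooley's estimate for $Q=o(x/\log x)$.

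\begin{theorem}\label{T2}
Fix an integer $r\geq 2$ and $B>0$. If $x\to\infty$ and $Q=o(x/\log x)$, then
\begin{equation*}
\sum_{q\leq Q}\varphi(q)^{r-2}\!\!\sum_{\substack{1\leq a\leq q\\ \gcd(a,q)=1}}\!\!E(x;q,a)^r
=\big(\mu_r+o(1)\big)(x\log x)^{r/2}\sum_{q\leq Q}\varphi(q)^{\frac r2-1}
+O\left(\frac{x^r}{(\log x)^{B}}\right).
\end{equation*}
\end{theorem}

Consider next the periodic set $\MM_Q=\{c/p:\ p\in\PP,\ p\leq Q,\ c\in\Z,\ p\nmid c\}$. It has $\Phi_Q=\sum_{p\leq Q}(p-1)$ elements in $(0,1)$. The spacings of the full Farey sequence are not Poissonian \cite{BZ,Ha}. Xiong and Zaharescu \cite{XZ} proved that the pair correlation of $\MM_Q$ is Poissonian (see also \cite{CC}), which does not determine the gap distribution. We obtain all the correlations, and hence the gaps.

\begin{theorem}\label{T3}
{\em (i)} Fix bounded intervals $K_1,\dots,K_t\subseteq\R$ and $\delta>0$. The number of tuples $(\gamma_0,\dots,\gamma_t)$ of distinct elements of $\MM_Q$ with $\gamma_0\in(0,1)$ and $\Phi_Q(\gamma_i-\gamma_0)\in K_i$ for $1\leq i\leq t$ is
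\begin{equation*}
\Phi_Q\Big(|K_1|\cdots|K_t|+O\big((\log Q)^{-1+\delta}\big)\Big).
\end{equation*}

{\em (ii)} List the positive elements of $\MM_Q$ as $\gamma_1<\gamma_2<\cdots$. For all $s_1,\dots,s_t>0$,
\begin{equation*}
\lim_{Q\to\infty}\frac{1}{\Phi_Q}\#\big\{j\leq\Phi_Q:\ \Phi_Q(\gamma_{j+i}-\gamma_{j+i-1})>s_i\ \text{for}\ 1\leq i\leq t\big\}=e^{-s_1-\dots-s_t}.
\end{equation*}
\end{theorem}

In \cite{BG} scatterers are removed from $\Z^2$ according to one congruence. Suppose that we keep instead the vertical segments of length $2\eps$ centered at the points of $\PP\times\Z$. The horizontal free path of the ray of slope $y$ from the origin is then $\tau_\eps(y)=\min\{p\in\PP:\operatorname{dist}(py,\Z)\leq\eps\}$, and the dilogarithmic law of \cite{BG} gives way to an exponential one.

\begin{theorem}\label{T4}
For every $s>0$,
\begin{equation*}
\lim_{\eps\to0^+}\left|\left\{y\in[0,1]:\ \tau_\eps(y)>\frac{s}{\eps}\log\frac1\eps\right\}\right|=e^{-2s}.
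\end{equation*}
\end{theorem}

Our parametrization of fractions resembles that of \cite[Section 3]{BG}. There the scatterers next to a Farey fraction of denominator $q$ are arranged in a chain of mediants, with denominators $kq+a$. One fixes $q$ and replaces the sum over the neighboring denominator $a$ by an integral, with a density that records the congruence. Now the denominators in such a chain form an arithmetic progression, and a similar sum appears in our problems, with one congruence for each small prime. Kloosterman sums cannot detect primes along the chain, and we use Leng's bound for Gowers norms \cite{Le} in their place. The integral becomes a random model of the kind introduced by Granville \cite{Gr}.

Related averages of prime tuples occur in earlier work. Bienvenu \cite{Bi} allowed coefficients of polylogarithmic size in the Green--Tao--Ziegler theorem. Matthiesen, Ter\"av\"ainen and Wang \cite{MTW} used Leng's bound to count fixed patterns for almost all common differences. Closest in method, Kravitz, Woo and Xu \cite{KWX} used it to prove a Poisson law for prime values of almost all polynomials, in a window that moves along the inputs. In Theorem \ref{T1} the window is the initial segment of the progression and the class varies, for an individual modulus.

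We do not obtain Theorem \ref{T1} for every $q$, nor when $x/q$ exceeds all powers of $\log q$. In particular the conjecture of de la Bret\`eche and Fiorilli \cite{BF} for $q\leq x^{1-\eps}$ is untouched. Implied constants may depend on all fixed parameters, and are ineffective because of Siegel's theorem.

\section{The contribution of a fixed denominator}

Let $1\leq a<q$ be coprime. Define $b$ and $b'$ by $1\leq b<q$ and $b'q-ab=1$. The map $a\mapsto b$ permutes the reduced classes, and $(q,b)$, $(a,b')$ form a basis of $\Z^2$. Write $(n,c)=k(q,b)+l(a,b')$. Then the reduced fractions $c/n\neq b/q$ with $n>0$ correspond bijectively to the vectors $v=(k,l)$ with $\gcd(k,l)=1$, $l\neq0$ and $kq+la>0$, and
\begin{equation}\label{2.1}
n=n_v(a):=kq+la,\qquad \frac cn-\frac bq=\frac{l}{qn}.
\end{equation}
The chain of mediants is the row $l=1$. In this section we count the $a$ for which several $n_v(a)$ are prime.

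For squarefree $P$ put $\Lambda_P(n)=\frac{P}{\varphi(P)}\one_{\gcd(n,P)=1}$, and write $e(y)=e^{2\pi iy}$. For $f:\Z/M\Z\to\mathbb C$ let $\Delta_hf(n)=f(n+h)\overline{f(n)}$, and define the Gowers norms by
\begin{equation*}
\|f\|_{U^j}^{2^j}=\E_{n,h_1,\dots,h_j}\,\Delta_{h_1}\cdots\Delta_{h_j}f(n).
\end{equation*}
For $f$ on $\Z$ set $\|f\|_{U^j[X]}=\|f\one_{[1,X]}\|_{U^j}/\|\one_{[1,X]}\|_{U^j}$, computed modulo any $M>2^jX$. The following known estimate for the von Mangoldt function $\Lambda$ is our only deep input.

\begin{lemma}\label{L1}
Let $w=\exp((\log X)^{1/10})$ and $W=\prod_{p\leq w}p$. For all $j\geq2$ and $B>0$,
\begin{equation*}
\|\Lambda-\Lambda_W\|_{U^j[X]}\ll_{j,B}(\log X)^{-B}.
\end{equation*}
\end{lemma}

\begin{proof}
Suppose that $L(\cdot,\chi)$ has a real zero $\beta\geq1-c_0/\log w$ for a primitive character $\chi$ of conductor $q_1\leq w$, where $c_0$ is a small absolute constant. In that case put $\tilde\Lambda(n)=\Lambda_W(n)(1-\chi(n)n^{\beta-1})$, and otherwise put $\tilde\Lambda=\Lambda_W$. By \cite[Theorem 6]{Le}, restated in \cite[Section 4]{MTW}, we have $\|\Lambda-\tilde\Lambda\|_{U^j[X]}\ll\exp(-(\log X)^{c})$ with $c=c(j)>0$. When the zero exists, \cite[Theorem 2.5]{TT} gives $\|\tilde\Lambda-\Lambda_W\|_{U^j[X]}\ll q_1^{-c}$. Siegel's theorem shows that $q_1$ exceeds every fixed power of $\log X$ for large $X$.
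\end{proof}

\begin{lemma}\label{L2}
Let $M$ be prime, and let $k_i,l_i\in\Z/M\Z$, $1\leq i\leq t$, be such that $l_i\neq0$ and the ratios $k_i/l_i$ are distinct. If $f_i:\Z/M\Z\to\mathbb C$ and $|f_i|\leq1$, then
\begin{equation*}
\sum_{q\bmod M}\max_J\bigg|\sum_{a\in J}\prod_{i=1}^tf_i(k_iq+l_ia)\bigg|\ll M^2(\log M)\min_i\|f_i\|_{U^{t+1}},
\end{equation*}
where $J$ runs over the subintervals of $[1,M]$.
\end{lemma}

\begin{proof}
By symmetry it is enough to obtain the bound with $f_1$. The Fourier coefficients of $\one_J$ are $O((1+|h|)^{-1})$ for $|h|\leq M/2$, uniformly in $J$. So it suffices to show, for each $h$, that
\begin{equation*}
\Sigma:=\E_q\bigg|\E_a\,e\Big(\frac{ha}{M}\Big)\prod_if_i(k_iq+l_ia)\bigg|\leq\|f_1\|_{U^{t+1}}.
\end{equation*}
Put $\alpha_i=k_i/l_i$, $g_1(n)=e(hn/M)f_1(l_1n)$, and $g_i(n)=f_i(l_in)$ for $i>1$. Then $\Sigma=\E_q|\E_a\prod_ig_i(a+\alpha_iq)|$ and $\|g_1\|_{U^{t+1}}=\|f_1\|_{U^{t+1}}$. The generalized von Neumann inequality \cite[Lemma 11.4]{TV} gives $|\E_{a,q}\prod_iG_i(a+\alpha_iq)|\leq\|G_1\|_{U^t}$ whenever $|G_i|\leq 1$; for $t=1$ this is trivial. Hence, by the Cauchy--Schwarz and H\"older inequalities,
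\begin{equation*}
\Sigma^2\leq\E_{m}\E_{a,q}\prod_i\Delta_mg_i(a+\alpha_iq)\leq\E_m\|\Delta_mg_1\|_{U^t}\leq\|g_1\|_{U^{t+1}}^2 .\qedhere
\end{equation*}
\end{proof}

Fix $r,A,B\geq1$. From now on $N$ is large, $L=\log N$ and $q\in(N,2N]$. Set
\begin{equation*}
\VV=\big\{(k,l)\in\Z^2:\ \gcd(k,l)=1,\ l\neq0,\ |k|,|l|\leq L^A\big\},\qquad
z=L^{2A+B+1},\qquad P=\prod_{\substack{p\leq z\\ p\nmid q}}p .
\end{equation*}
Let $u$ be uniform in $(0,1)$, and let $\xi$ be uniform in $\Z/P\Z$ and independent of $u$. They model the size and the residue of $a/q$. For $v=(k,l)$ and an interval $I\subseteq[\sqrt N,\infty)$ define the random variable
\begin{equation*}
\varpi(v,I)=\frac{q}{\varphi(q)}\,\Lambda_P(k+l\xi)\,\frac{\one_I\big(q(k+lu)\big)}{\log\big(q(k+lu)\big)},
\end{equation*}
read as $0$ when $q(k+lu)\notin I$. Both $q/\varphi(q)$ and $P/\varphi(P)$ are $O(\log L)$, so
\begin{equation}\label{2.2}
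0\leq\varpi(v,I)\ll\eta:=\frac{(\log L)^2}{L}.
\end{equation}

\begin{proposition}\label{P1}
There is a set $\EE_N$ of $O(NL^{-B})$ integers with the following property. Let $q\in(N,2N]\setminus\EE_N$ and $t\leq r$. Let $v_i=(k_i,l_i)$, $1\leq i\leq t$, be distinct elements of $\VV$ with $\gcd(l_i,q)=1$, and let $I_i\subseteq[\sqrt N,\infty)$ be intervals. Then, uniformly in these data,
\begin{equation*}
\E^*\prod_{i=1}^t\one_{\PP\cap I_i}\big(n_{v_i}(a)\big)=\E\prod_{i=1}^t\varpi(v_i,I_i)+O(L^{-B}).
\end{equation*}
\end{proposition}

\begin{proof}
If $v_i=-v_j$ for some $i,j$, both expectations vanish. We may therefore assume that $0<|k_il_j-k_jl_i|\leq2L^{2A}$ for $i\neq j$.

Take $X=\lceil4NL^A\rceil$ and a prime $M\in(2^{r+1}X,2^{r+2}X]$. Let $w,W$ be as in Lemma \ref{L1}. Put $f=\Lambda\one_{\PP\cap[1,X]}$ and $g=\Lambda_W\one_{[1,X]}$, which are both $O(L)$. Since $|n_{v_i}(a)|\leq X$ for $1\leq a\leq 2N$, their values at $n_{v_i}(a)$ are unchanged when we regard them as functions on $\Z/M\Z$.

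By H\"older's inequality, the $O(\sqrt X)$ proper prime powers affect the norm in Lemma \ref{L1} by at most a negative power of $X$. Thus $\|f-g\|_{U^{t+1}}$ is smaller than any power of $1/L$. We replace $f$ by $g$ one factor at a time, apply Lemma \ref{L2} after dividing the functions by $O(L)$, and sum over the $O(L^{2Ar})$ tuples. This gives
\begin{equation*}
\sum_{t\leq r}\ \sum_{v_1,\dots,v_t}\ \sum_{N<q\leq2N}\ \max_{J\subseteq(0,q]}\bigg|\sum_{a\in J}\Big(\prod_if(n_{v_i}(a))-\prod_ig(n_{v_i}(a))\Big)\bigg|\ll N^2L^{-2B-1}.
\end{equation*}
Let $\EE_N$ consist of the $q$ for which one of these maxima exceeds $NL^{-B-1}$. It has $O(NL^{-B})$ elements.

Now let $J\subseteq(0,q]$ be an interval on which all the $n_{v_i}$ are positive. Denote by $\nu_p$ the number of roots of $\prod_in_{v_i}(a)$ modulo $p$, and put $\beta_p=(1-\frac1p)^{-t}(1-\frac{\nu_p}{p})$. Since $\gcd(l_i,k_iq)=1$, no form vanishes identically modulo $p$, so $\nu_p\leq t$. We claim that
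\begin{equation}\label{2.3}
\sum_{a\in J}\prod_ig(n_{v_i}(a))=|J|\prod_{p\leq w}\beta_p+O(NL^{-B-1}).
\end{equation}
If $\nu_p=p$ for some $p$, the sum and the product are zero. Otherwise we use the fundamental lemma of the sieve \cite[Theorem 6.9]{FI}, in dimension $t$ and with level $\sqrt N$. The number of $a\in J$ avoiding the roots for all $p\leq w$ is
\begin{equation*}
|J|\prod_{p\leq w}\Big(1-\frac{\nu_p}p\Big)\Big(1+O\big(e^{-L/(2\log w)}\big)\Big)+O\big(\sqrt N L^t\big),
\end{equation*}
and \eqref{2.3} follows on multiplying by $(W/\varphi(W))^t\ll L^t$.

We compute the product in \eqref{2.3}. For $p\mid q$ we have $\nu_p=1$ and $\beta_p=(1-\frac1p)^{1-t}$. The prime factors of $q$ above $w$ would contribute only $1+O(L/w)$. For $p\mid P$ the substitution $a=q\xi$ shows that $\beta_p=\E\prod_i\Lambda_p(k_i+l_i\xi)$. For $p>z$ with $p\nmid q$ the $t$ roots exist and are distinct, so $\beta_p=1+O(p^{-2})$. Consequently
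\begin{equation*}
\prod_{p\leq w}\beta_p=\frac{\varphi(q)}{q}\,\mathfrak S\cdot\big(1+O(z^{-1})\big),\qquad
\mathfrak S:=\Big(\frac q{\varphi(q)}\Big)^t\,\E\prod_i\Lambda_P(k_i+l_i\xi)\ll(\log L)^{2t}.
\end{equation*}

If $n_{v_1}(a)$ is prime and $\gcd(a,q)>1$, then $n_{v_1}(a)$ divides $q$. This happens for only $O(L)$ values of $a$. Since $\varphi(q)\gg N/L$, we conclude for $q\notin\EE_N$ that
\begin{equation}\label{2.4}
\E^*\Big(\one_J(a)\prod_if(n_{v_i}(a))\Big)=\frac{|J|}{q}\,\mathfrak S+O(L^{-B}).
\end{equation}
The real $a\in(0,q]$ with $n_{v_i}(a)\in I_i$ for all $i$ form an interval. On it, $\prod_i(\log n_{v_i}(a))^{-1}$ is a product of monotone functions with values in $(0,1]$, so its variation is $O(1)$. Partial summation in \eqref{2.4}, followed by the substitution $a=qu$, proves the proposition.
\end{proof}

\section{The contribution of the chain of mediants}

In this section we prove Theorem \ref{T1} (i). Apply Proposition \ref{P1} with $A+1$ and $B+(A+1)r+1$ in place of $A$ and $B$, and take $q\notin\EE_N$. Let $q\leq x\leq q(\log q)^A$, and set
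\begin{equation*}
H=\frac xq,\qquad \sigma=\sqrt{1+\lambda},\qquad I=[\sqrt N,x].
\end{equation*}
Note that $1\leq H\ll\lambda L$ and $H+\lambda\ll L^{A+1}$. For $0\leq k\leq H$ write $\varpi_k=\varpi((k,1),I)$, and consider
\begin{equation*}
S(a)=\sum_{0\leq k\leq H}\one_{\PP\cap I}(kq+a),\qquad V=\sum_{0\leq k\leq H}\varpi_k .
\end{equation*}
We have $S(a)=\pi(x;q,a)$ outside at most $\sqrt N$ classes, where the two differ by $1$. So we may replace $\pi(x;q,a)$ by $S(a)$ in \eqref{1.1}.

By \eqref{2.2} the $\varpi_k$ lie in $[0,1]$. Given $(u,\xi)$, let $\tilde S$ be a sum of independent zero-one variables with means $\varpi_k$. The $t$th factorial moment of $\tilde S$ is the sum of $\E\,\varpi_{k_1}\cdots\varpi_{k_t}$ over distinct $k_1,\dots,k_t$. By Proposition \ref{P1} it agrees with that of $S$ up to $O(H^tL^{-B-(A+1)r-1})$, for $t\leq r$. Expanding the central moment in factorial moments, we get
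\begin{equation}\label{3.1}
\E^*(S-\lambda)^r=\E(\tilde S-\lambda)^r+O(L^{-1}).
\end{equation}
It remains to show that the congruence conditions hardly disturb the conditional mean $V$ of $\tilde S$.

\begin{lemma}\label{L3}
The variable $D=(V-\lambda)/\sigma$ satisfies $\E D\ll N^{-1/3}$ and, for every fixed integer $j\geq1$,
\begin{equation*}
\E D^{2j}\ll\left(\frac{(\log L)^4}{L}\right)^j .
\end{equation*}
\end{lemma}

\begin{proof}
The function $\Lambda_P$ has mean $1$, so $\E V=\varphi(q)^{-1}\int_I dy/\log y=\lambda+O(N^{-1/3})$.

Montgomery and Vaughan \cite{MV} proved the following. The number of integers coprime to $P$ among $\xi+1,\dots,\xi+h$ has mean $h_0=h\varphi(P)/P$, and its central moment of order $2j$ is $O_j(h_0^j+h_0)$, uniformly in $P$ and $h$. Let $K$ be an interval of length at most $H$. For fixed $u$, the integers $k$ with $k+u\in K$ are consecutive, and their number is $|K|+O(1)$. Therefore, with $\|\cdot\|_{2j}$ the norm in $L^{2j}$,
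\begin{equation}\label{3.2}
\Big\|\sum_k\Lambda_P(k+\xi)\one_K(k+u)-|K|\,\Big\|_{2j}\ll\frac{P}{\varphi(P)}\sqrt H\ll\sqrt H\log L.
\end{equation}
The function $y\mapsto\one_I(qy)/\log(qy)$ decreases on its support, starting from the value $2/L$. It is thus a positive mixture of indicators $\one_K$, of total mass $2/L$. Minkowski's inequality and \eqref{3.2} give
\begin{equation*}
\|V-\E V\|_{2j}\ll\frac{q}{\varphi(q)}\cdot\frac{\sqrt H\log L}{L}\ll\frac{\sigma(\log L)^2}{\sqrt L}.\qedhere
\end{equation*}
\end{proof}

The $j$th cumulant of a zero-one variable with mean $\varpi$ is $\varpi+O_j(\varpi^2)$, and equals $\varpi$ for $j=1$. Cumulants add under independence. Since $V=\lambda+\sigma D$, \eqref{2.2} shows that the conditional cumulants of $(\tilde S-\lambda)/\sigma$, given $(u,\xi)$, are
\begin{equation*}
\kappa_1=D,\qquad \kappa_j=\lambda\sigma^{-j}+\sigma^{1-j}D+O\big(\eta(1+|D|)\big)\quad(j\geq2).
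\end{equation*}
The conditional $r$th moment is the sum, over all partitions $\Pi$ of $\{1,\dots,r\}$, of $\prod_{C\in\Pi}\kappa_{|C|}$. The coefficients $\lambda\sigma^{-j}$ and $\sigma^{1-j}$ are at most $1$ for $j\geq2$. Multiplying out, we find
\begin{equation*}
\sigma^{-r}\,\E\big((\tilde S-\lambda)^r\,\big|\,u,\xi\big)=\sigma^{-r}m_r(\lambda)+cD+O\big(\eta+D^2+D^{2r}\big),
\end{equation*}
where $c=O(1)$ depends only on $r$ and $\lambda$. We take expectations and use Lemma \ref{L3} and \eqref{3.1}. As $\EE_N$ does not depend on $x$, this proves \eqref{1.1}.

\section{End of the proof of Theorems \ref{T1} and \ref{T2}}

We first pass from $\pi(x;q,a)$ to $E(x;q,a)$.

\begin{proposition}\label{P2}
Suppose that \eqref{1.1} holds for $q$, with the exponents $r$ and $2r$, throughout the range $q\leq x\leq q(\log q)^A$. Then for $x$ in this range with $\lambda\geq1$,
\begin{equation*}
\E^*E(x;q,a)^r=\left(\mu_r+O\Big(\frac1{\sqrt\lambda}+\frac{(\log\log x)^4}{\log x}\Big)\right)\left(\frac{x\log x}{\varphi(q)}\right)^{r/2}.
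\end{equation*}
\end{proposition}

\begin{proof}
Put $R(y)=\pi(y;q,a)-\li(y)/\varphi(q)$. Partial summation gives
\begin{equation*}
E(x;q,a)=R(x)\log x-\int_2^xR(y)\,\frac{dy}{y}-\frac{2}{\varphi(q)}.
\end{equation*}
Let $\|\cdot\|$ be the $L^{2r}$ norm with respect to $\E^*$. For $q\leq y\leq x$ we have $\|R(y)\|\ll\sqrt\lambda$ by \eqref{1.1}. For $y<q$ the count $\pi(y;q,a)$ is $1$ in at most $y$ classes and $0$ in the others, so $\|R(y)\|\ll(y/q)^{1/(2r)}q/\varphi(q)$. Both $\log(x/q)$ and $q/\varphi(q)$ are $O(\log\log x)$. By Minkowski's inequality,
\begin{equation*}
\left\|\frac{E(x;q,a)}{\sqrt\lambda\,\log x}-\frac{R(x)}{\sqrt\lambda}\right\|\ll\frac{\log\log x}{\log x}.
\end{equation*}
The result now follows from H\"older's inequality, \eqref{1.1}, and the relation $\lambda\log x=(1+O(1/\log x))\,x/\varphi(q)$.
\end{proof}

To construct $\mathcal Q$, apply Theorem \ref{T1} (i) with $B=3$ and all integers $r,A\leq j$, for $N$ a power of $2$. There is an increasing sequence $(N_j)$ such that, for $N\geq N_j$, the exceptional sets together contain at most $N(\log N)^{-2}$ integers of $(N,2N]$. Delete them when $N_j\leq N<N_{j+1}$, and let $\mathcal Q$ be what remains. Then \eqref{1.1} holds for all large $q\in\mathcal Q$, whatever the fixed $r$ and $A$.

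For $x=s\varphi(q)\log q$ we have $q\leq x\leq q(\log q)^2$ for large $q$, and $\lambda\to s$. If instead $x/(\varphi(q)\log q)\to\infty$ and $x\leq q(\log q)^A$, then $\lambda\to\infty$ and Proposition \ref{P2} applies. The Poisson and normal laws are determined by their moments, so Theorem \ref{T1} (ii) follows.

We turn to Theorem \ref{T2}. Put $Q_1=x(\log x)^{-B-r}$. For $q\leq x$ we have the trivial bound
\begin{equation}\label{4.1}
E(x;q,a)\ll\frac{x\log x}{\varphi(q)}.
\end{equation}
The Barban--Davenport--Halberstam theorem (see \cite{H1}) gives $\sum_{q\leq Q_1}\varphi(q)\,\E^*E(x;q,a)^2\ll xQ_1\log x$. With \eqref{4.1}, the moduli $q\leq Q_1$ therefore contribute
\begin{equation*}
\ll(x\log x)^{r-2}\,xQ_1\log x\ll x^r(\log x)^{-B}
\end{equation*}
to the left side of the theorem. Their contribution to the main term is $\ll(xQ_1\log x)^{r/2}\ll x^r(\log x)^{-B}$.

The range $Q_1<q\leq Q$ is covered by $O(\log\log x)$ dyadic intervals, and in it $q\leq x\leq q(\log q)^{B+r+1}$. By Theorem \ref{T1} (i), the hypothesis of Proposition \ref{P2} fails for only $O(N(\log N)^{-B-r-1})$ moduli in each such interval $(N,2N]$. By \eqref{4.1}, an exceptional modulus contributes $O((x\log x)^r/\varphi(q))$ to either side. The total is again $O(x^r(\log x)^{-B})$.

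For the remaining moduli $\lambda\geq\li(x)/Q\to\infty$. Proposition \ref{P2} shows that each contributes $(\mu_r+o(1))(x\log x)^{r/2}\varphi(q)^{r/2-1}$, uniformly in $q$. This proves Theorem \ref{T2}.

\section{The conversion from progressions to fractions with prime denominators}

The neighbors of a fraction $b/q$ occupy several rows $l$ in \eqref{2.1}. We need to know that different rows are nearly uncorrelated. In this section $q\in(N,2N]$ is prime, so $P$ is the product of all primes up to $z$. We use Proposition \ref{P1} with $r=t$, $A=2$, and $B$ sufficiently large in terms of $t$.

\begin{lemma}\label{L4}
Let $T,H\geq1$. For each integer $l$ with $1\leq|l|\leq H$ let $J_l$ be an interval of length at most $T$, and put
\begin{equation*}
Y=\sum_{1\leq|l|\leq H}\ \sum_{k\in\Z}\Lambda_P(k+l\xi)\one_{J_l}(k+lu).
\end{equation*}
Then $\E Y=\sum_l|J_l|$, and $\Var Y\ll_\delta TH^{1+\delta}\log z$ for every $\delta>0$.
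\end{lemma}

\begin{proof}
The variable $\alpha=u-\xi$ is uniform on $\R/P\Z$. Substituting $m=k+l\xi$ gives
\begin{equation*}
Y=\sum_lF_l(l\alpha),\qquad F_l(y)=\sum_{m\in\Z}\Lambda_P(m)\one_{J_l}(m+y).
\end{equation*}
The function $F_l$ has period $P$. Let $\rho\in P^{-1}\Z$ have denominator $d$. By the evaluation of Ramanujan sums, the Fourier coefficient of $F_l$ at $\rho$ is
\begin{equation*}
c_l(\rho)=\frac{\mu(d)}{\varphi(d)}\int_{J_l}e(-\rho y)\,dy .
\end{equation*}
Hence $c_l(0)=|J_l|$, which gives $\E Y$. For $\rho\neq 0$ we have $|c_l(\rho)|\leq\min\{T,|\rho|^{-1}\}/\varphi(d)$.

Write $l=gh$ and $l'=gh'$ with $g=\gcd(l,l')$. The covariance of $F_l(l\alpha)$ and $F_{l'}(l'\alpha)$ is the sum of $c_l(\rho)\overline{c_{l'}(\rho')}$ over $l\rho=l'\rho'\neq0$. Since $h$ and $h'$ are coprime, the solutions are $\rho=h'j/d$ and $\rho'=hj/d$, with $d\mid P$, $j\neq0$ and $\gcd(j,d)=1$. Their denominators are $d/\gcd(d,h')$ and $d/\gcd(d,h)$.

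For $X>0$ we have $\sum_{j\geq1}\min\{T,X/j\}^2\leq\int_0^\infty\min\{T,X/y\}^2dy=2TX$. Applying the Cauchy--Schwarz inequality in $j$, we bound the modulus of the covariance by
\begin{equation*}
\begin{split}
\frac{4T}{\sqrt{|hh'|}}&\sum_{d\mid P}\frac{d}{\varphi(d/\gcd(d,h))\,\varphi(d/\gcd(d,h'))}\\
&\leq\frac{4T}{\sqrt{|hh'|}}\prod_{p\mid hh'}\Big(1+\frac p{p-1}\Big)\prod_{p\leq z}\Big(1+\frac{p}{(p-1)^2}\Big)
\ll_\delta\frac{TH^{\delta/2}\log z}{\sqrt{|hh'|}}.
\end{split}
\end{equation*}
Finally, the sum of $|hh'|^{-1/2}$ over $g\leq H$ and $1\leq|h|,|h'|\leq H/g$ is $O(H\log2H)$.
\end{proof}

Let $T,H\geq1$ satisfy $TH\ll L$. For $1\leq i\leq t$ and $1\leq|l|\leq H$ let $I_{i,l}\subseteq[qL^{-2},qT]$ be intervals, possibly empty. Denote by $C(a)$ the number of tuples of distinct primitive vectors $v_i=(k_i,l_i)$ with $1\leq|l_i|\leq H$ and $n_{v_i}(a)\in\PP\cap I_{i,l_i}$ for all $i$. Each row offers at most $T+1$ values of $k$, so
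\begin{equation}\label{5.1}
C(a)\ll L^t .
\end{equation}

\begin{proposition}\label{P3}
For every prime $q\in(N,2N]\setminus\EE_N$ and every $\delta>0$,
\begin{equation*}
\E^*C(a)=\prod_{i=1}^t\bigg(\frac1{qL}\sum_{1\leq|l|\leq H}|I_{i,l}|\bigg)+O(L^{-1+\delta}).
\end{equation*}
\end{proposition}

\begin{proof}
All vectors that occur satisfy $|k|\leq T+H\leq L^2$, so Proposition \ref{P1} applies to each tuple, with a total error $O(L^{-1})$. On the intervals $I_{i,l}$ we have $\log n=L+O(\log L)$, and $q/\varphi(q)=1+O(N^{-1})$. Thus
\begin{equation}\label{5.2}
\E^*C(a)=\frac{1+O(L^{-1}\log L)}{L^t}\ \E\sum_{v_1,\dots,v_t}\prod_{i=1}^t\Lambda_P(k_i+l_i\xi)\one_{I_{i,l_i}}\big(q(k_i+l_iu)\big)+O(L^{-1}),
\end{equation}
where the $v_i$ are distinct and primitive. We can drop primitivity, because a common prime factor of $k$ and $l$ divides $P$ and forces $\Lambda_P(k+l\xi)=0$. Dropping distinctness changes the sum by $O(L^{t-1}(\log L)^t)$. The sum then factors as $Y_1\cdots Y_t$, where $Y_i$ is the variable of Lemma \ref{L4} with $J_l=q^{-1}I_{i,l}$.

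Pointwise $0\leq Y_i\ll L\log L$. Expand the product about the means $\E Y_i$. The linear terms have expectation zero, so Lemma \ref{L4} gives
\begin{equation*}
\E(Y_1\cdots Y_t)-\prod_i\E Y_i\ll(L\log L)^{t-2}\sum_i\Var Y_i\ll L^{t-1+\delta}.
\end{equation*}
Substituting in \eqref{5.2} completes the proof.
\end{proof}

In both applications the intervals are the horizontal sections $I_l$ of a bounded convex region $\Omega$ in the strip $0<n\leq Q$ of the $(n,l)$-plane. The length of a section is at most $Q$ and is a unimodal function of $l$. Therefore
\begin{equation}\label{5.3}
\sum_{l\in\Z\setminus\{0\}}|I_l|=\operatorname{area}(\Omega)+O(Q).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T3}]
Choose $c\geq1$ with $K_i\subseteq[-c,c]$ for all $i$. By the prime number theorem, $Q^2/(2\Phi_Q)=\log Q+O(1)$. Fix a prime $q\leq Q$ and let $\gamma_0=b/q$. By \eqref{2.1}, the fractions $\gamma_i$ to be counted correspond to the primitive vectors with $l\neq0$ for which $n=n_v(a)$ is prime and $(n,l)$ lies in the triangle
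\begin{equation*}
\Omega_i=\Big\{(n,l):\ 0<n\leq Q,\ \frac{\Phi_Q\,l}{qn}\in K_i\Big\},\qquad
\operatorname{area}(\Omega_i)=\frac{q|K_i|Q^2}{2\Phi_Q}.
\end{equation*}
Here $|l|\leq H:=cqQ/\Phi_Q$.

If $H<1$, there is nothing to count. The corresponding primes satisfy $q\ll Q/\log Q$ and account for a proportion $O((\log Q)^{-2})$ of the fractions $\gamma_0$.

If $H\geq1$, take $T=Q/q$ and let $N$ be the power of $2$ with $q\in(N,2N]$. Then $Q/\log Q\ll q\leq Q$, so $L=\log Q+O(\log\log Q)$ and $TH\ll L$. Also $n\geq\Phi_Q/(cq)\gg Q/\log Q$ whenever $(n,l)\in\Omega_i$ and $|l|\geq1$. The hypotheses on the intervals $I_{i,l}$ are therefore satisfied. For $q\notin\EE_N$, Proposition \ref{P3} and \eqref{5.3} give
\begin{equation*}
\E^*C(a)=|K_1|\cdots|K_t|+O\Big((\log Q)^{-1+\delta}+\frac{Q}{q\log Q}\Big).
\end{equation*}

Multiply by $(q-1)/\Phi_Q$ and sum over $q$. The second error term sums to $O(1/\log Q)$. There are $O(Q(\log Q)^{-B})$ exceptional primes, and by \eqref{5.1} they contribute $O((\log Q)^{t+1-B})$. This proves (i).

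Now choose $\gamma_0$ uniformly in $\MM_Q\cap(0,1)$ and consider the point process $\Phi_Q(\MM_Q-\gamma_0)\setminus\{0\}$. By (i), the joint factorial moments of its counts in disjoint bounded intervals converge to those of a Poisson process of intensity $1$. These moments determine the law, so the process converges in distribution. The positions of its first $t$ positive points converge as well, which is (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Put $Q=s\eps^{-1}\log(1/\eps)$, so that $\eps Q\sim s\log Q$. Fix $\kappa\in(0,1)$. Let $Z(y)$ count the fractions $c/p\in\MM_Q$ with $p>\kappa Q$ and $|y-c/p|\leq\eps/p$. If $\tau_\eps(y)>Q$, then $Z(y)=0$. The converse fails only when the ray meets a scatterer with $p\leq\kappa Q$ or $p\mid c$. The slopes $y\in[0,1]$ for which this happens have measure at most $2\eps\pi(\kappa Q)+O(\eps)=2\kappa s+o(1)$.

For $t\geq0$, single out one fraction $b/q$ counted by $Z(y)$ and write $y=b/q+h$. Then \eqref{2.1} gives
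\begin{equation*}
\int_0^1Z(Z-1)\cdots(Z-t)\,dy=\sum_{\substack{q\in\PP\\ \kappa Q<q\leq Q}}(q-1)\int_{-\eps/q}^{\eps/q}\E^*C_h(a)\,dh .
\end{equation*}
Here $C_h=1$ if $t=0$. Otherwise $C_h$ is the count $C$ in which the $I_{i,l}$, for every $i$, are the sections of the parallelogram
\begin{equation*}
\{(n,l):\ \kappa Q<n\leq Q,\ |l-qhn|\leq\eps q\}.
\end{equation*}
Its area is $2\eps q(1-\kappa)Q$, and we may take $T=1/\kappa$ and $H=2\eps Q$.

By Proposition \ref{P3} and \eqref{5.3}, $\E^*C_h\to(2s(1-\kappa))^t$ as $\eps\to0^+$, uniformly in $h$ and in the nonexceptional $q$. The exceptional $q$ are negligible by \eqref{5.1}. The sum of $2\eps(q-1)/q$ over the primes in $(\kappa Q,Q]$ tends to $2s(1-\kappa)$. Thus the factorial moments of $Z$ converge to those of the Poisson law of mean $2s(1-\kappa)$, and $|\{y\in[0,1]:Z(y)=0\}|\to e^{-2s(1-\kappa)}$. Letting $\kappa\to0^+$ proves the theorem.
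\end{proof}

\end{document}
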